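\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bQ}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\MC}{{\rm MC}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{Im}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
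\newcommand{\lra}{\longrightarrow}
\newcommand{\cl}[1]{\langle #1\rangle}

\title[The inverse Galois problem for $\GL_n(\F_2)$]
{Convolution of mod 2 local systems and the inverse Galois problem for $\GL_n(\F_2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $n$ the group $\GL_n(\F_2)$ is the Galois group of a regular extension of $\Q(t)$. Consequently the absolute Galois group of any number field has surjective mod $2$ representations of every dimension.

We start from three coverings of the projective line with group $\GL_3(\F_2)$ and convolve their local systems with mod $2$ hypergeometric sheaves. The intermediate steps require roots of unity in both the ground field and the coefficient field, but the result descends to $\Q$ and to $\F_2$. For $n\ge 3$ different from $5,6,7,11$ we also realize the automorphism group of $\GL_n(\F_2)$, and deduce that all finite embedding problems over number fields with kernel $\GL_n(\F_2)$ are properly solvable.
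\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\bQ$ be the algebraic closure of $\Q$ in $\C$ and put $G_\Q=\Gal(\bQ/\Q)$. A finite extension $E/\Q(t)$ is called regular if $\Q$ is algebraically closed in $E$. The inverse Galois problem asks whether every finite group is a quotient of $G_\Q$. One expects more, namely that every finite group is the Galois group of a regular extension of $\Q(t)$.

Many classical groups have been realized by the rigidity method and by the action of braid groups (see \cite{MM} and its bibliography). For general linear groups, V\"olklein \cite{V1} and Dettweiler--Reiter \cite{DR} realized $\GL_n(\F_q)$ in many cases where $n$ is large compared with $q$. Their constructions use a nontrivial character with values in $\F_q^\times$, so they do not apply to $q=2$. The groups $\GL_n(\F_2)$ are simple for $n\ge3$, and the first few have been treated individually. One has $\GL_2(\F_2)\simeq S_3$, $\GL_3(\F_2)\simeq\PSL_2(\F_7)$ (see \cite{La}, \cite{Ma}) and $\GL_4(\F_2)\simeq A_8$. For $n=5$ see \cite{Ko}, where a polynomial is computed. For $n=6$, Barth and Wenz \cite{BW} computed a family of coverings which gives non-regular realizations of the automorphism group over $\Q(t)$. We are not aware of a published result that covers infinitely many $n$.

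Our main result settles the problem for this family.

\begin{thm}\label{main}$($Theorem \ref{all}$)$
For every $n\ge1$ there is a regular Galois extension of $\Q(t)$ with group $\GL_n(\F_2)$. It can be chosen with at most five branch points, and with at most four if $n\neq6,7$.
\end{thm}

Hilbert's irreducibility theorem gives the following.

\begin{cor}
For every $n\ge2$, every number field has infinitely many linearly disjoint Galois extensions with group $\GL_n(\F_2)$.
\end{cor}

Let us explain the proof. By a theorem of McLaughlin, an irreducible subgroup of $\GL_n(\F_2)$ generated by transvections is the whole group unless it preserves an alternating form. So we look for mod $2$ local systems over $\Q$ which have transvections as local monodromy and are not self-dual. In rank three they come from coverings with group $\GL_3(\F_2)$. To change the rank we convolve on $\Gm$ with rank one local systems with coefficients in $\overline{\F}_2$. A single convolution is defined neither over $\Q$ nor over $\F_2$. However, these operations are invertible and commute, and a composite of them depends only on the divisor of a rational function $\phi\in\overline{\F}_2(z)$. If $\phi$ is a quotient of products of cyclotomic polynomials, both fields descend. The new rank is read off from $\phi$ and from the Jordan blocks at $0$ and $\infty$, and every $n$ can be reached.

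One of our three coverings has an extra symmetry, which survives the convolution.

\begin{thm}\label{main-aut}$($Theorem \ref{gar} and Corollary \ref{embed}$)$
Let $n\ge3$ and $n\ne5,6,7,11$. Then $\Aut(\GL_n(\F_2))$ is the Galois group of a regular extension of $\Q(t)$. Moreover, a finite embedding problem over a number field has a proper solution whenever each composition factor of its kernel is isomorphic to $\GL_n(\F_2)$ for some such $n$.
\end{thm}

\begin{rmk}
The tools are due to others. Middle convolution, and the description of hypergeometric sheaves as iterated convolutions, are due to Katz \cite{Ka1}, \cite{Ka2}. Gabber and Loeser \cite{GL} showed that hypergeometric sheaves become invertible modulo sheaves of Euler characteristic zero; Section \ref{ring} is an elementary version of this. The application of convolution to the inverse Galois problem, including the convolution of finite coverings, goes back to Dettweiler, Reiter and V\"olklein \cite{DR}, \cite{De}, \cite{V2}. Our contribution is the simultaneous descent to $\Q$ and $\F_2$, together with a choice of starting coverings that reaches every rank.
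\end{rmk}

Section \ref{group} contains the group theory. In Section \ref{conv} we set up the convolution, and in Section \ref{local} we compute its effect at $0$ and $\infty$. The three coverings are constructed in Section \ref{seeds}. Theorem \ref{main} is proved in Section \ref{global} and Theorem \ref{main-aut} in Section \ref{variant}. A reader interested only in $n\ge12$ may skip Section \ref{seven}.

\section{$\GL_n(\F_2)$}\label{group}
Throughout the paper $k=\overline{\F}_2$. Let $V$ be an $\F_2$-vector space of dimension $n\ge2$. A transvection is an element $g\in\GL(V)$ with $\rk(g-1)=1$.

\begin{thm}\label{mcl}$($McLaughlin \cite{Mc}$)$
A proper irreducible subgroup of $\GL(V)$ which is generated by transvections preserves a nondegenerate alternating form on $V$.
\end{thm}

McLaughlin shows more precisely that such a subgroup is symplectic, orthogonal, or a symmetric group of degree $n+1$ or $n+2$. We need the following consequence.

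\begin{lem}\label{crit}
Let $G$ be a proper irreducible subgroup of $\GL(V)$ such that $V\not\simeq V^\vee$ as $G$-modules. Let $G_0\ne1$ be a normal subgroup generated by transvections such that $G/G_0$ is cyclic. Then there is a prime $r$ such that every $g\in G$ whose image generates $G/G_0$ has the following property:
\begin{enumerate}
\item if $r$ is odd, $g$ is conjugate to $\xi g$ in $\GL(V\otimes k)$ for every $\xi\in k$ with $\xi^r=1$;
\item if $r=2$, every Jordan block of $g$ with eigenvalue $1$ has even size.
\end{enumerate}
\end{lem}
\begin{proof}
By Clifford's theorem $V=V_1\oplus\cdots\oplus V_m$, where the $V_i$ are irreducible $G_0$-modules whose isomorphism classes are conjugate under $G$. None of them is trivial, because $G_0\ne1$. A transvection in $G_0$ acts nontrivially on exactly one $V_i$. Hence the $V_i$ are pairwise non-isomorphic, and $G/G_0$ permutes them transitively.

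Suppose that $m=1$. The field ${\rm End}_{G_0}(V)$ acts on the line $\im(\tau-1)$ for a transvection $\tau\in G_0$, so it is $\F_2$. By Theorem \ref{mcl} there is then exactly one nonzero $G_0$-invariant bilinear form on $V$, and it is nondegenerate. Being unique, it is $G$-invariant. This contradicts $V\not\simeq V^\vee$.

Thus $m>1$. Let $r$ be a prime factor of $m$. Since $g$ permutes the $V_i$ cyclically, we can write $V=\bigoplus_{i\in\Z/r}W_i$ with $gW_i=W_{i+1}$. If $r$ is odd, the operator acting by $\xi^i$ on $W_i\otimes k$ conjugates $g$ to $\xi g$. If $r=2$, let $z$ act as $g$. Then $V\simeq\F_2[z]\otimes_{\F_2[z^2]}W_0$, so the $(z-1)$-primary part of $V$ is a sum of modules $\F_2[z]/(z^2-1)^l=\F_2[z]/(z-1)^{2l}$.
\end{proof}

\section{mod 2 local systems on $\Gm$}\label{conv}

\subsection{Notation}
By a local system we mean a lisse sheaf of finite-dimensional $k$-vector spaces on a dense open subset $U$ of $\Gm$ over $\bQ$. Equivalently, it is a representation of $\pi_1(U(\C))$ over $k$; the image is automatically finite. We identify local systems which agree on a smaller open set. The letter $j$ always denotes the inclusion of a dense open subset.

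For $s\in\bQ$, let $g_s$ be the monodromy along a small counterclockwise loop around $s$. Let $g_\infty$ be the monodromy along a large \emph{counterclockwise} circle. These are well defined up to conjugacy. The singular set is $S=\{s\in\bQ^\times\mid g_s\ne1\}$; it never contains $0$ or $\infty$.

For $\zeta\in k^\times$, let $\cL_\zeta$ be the rank one local system on $\Gm$ with $g_0=g_\infty=\zeta$. We write $\cF(f)$ for the pull-back of $\cF$ by a function $f$. The sheaf $\cL_\zeta(f)$ is multiplicative in $\zeta$ and in $f$, and it is trivial when $f$ is constant. For $\alpha\ne\beta$ in $k^\times$ put
$$\cH_{\alpha,\beta}=\cL_\alpha(x)\otimes\cL_{\beta/\alpha}(1-x).$$

\begin{dfn}
A local system is admissible if it is irreducible, its singular set $S$ has at least two elements, and $\rk(g_s-1)=1$ for all $s\in S$.
\end{dfn}

\subsection{Middle convolution}
The following theorem is due to Katz \cite{Ka2} for $\ell$-adic coefficients. Over an arbitrary coefficient field it was proved in terms of monodromy matrices by Dettweiler--Reiter \cite[Sections 2--4]{DR}; see also V\"olklein \cite{V2}. The description of the monodromy on parabolic cohomology by such matrices is also valid for arbitrary coefficients (see \cite{DW} and \cite{De}). The sign $\sim$ denotes similarity of linear operators.

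\begin{thm}\label{mc}
Let $\Sigma\subset\C$ be finite and $\lambda\in k^\times\setminus\{1\}$. Let $\cG$ be an irreducible local system of $k$-vector spaces on $\C\setminus\Sigma$ such that $g_s\ne1$ for at least two $s\in\Sigma$. Let $\MC_\lambda(\cG)$ be the local system on $\C\setminus\Sigma$ whose fibre at $t$ is
$$H^1\big(\PP^1,j_*(\cG(x)\otimes\cL_\lambda(x-t))\big),$$
and denote its local monodromy by $g'_s$. Then $\MC_\lambda(\cG)$ is irreducible of rank
$$\sum_{s\in\Sigma}\rk(g_s-1)+\rk(\lambda g_\infty-1)-\rk\cG,$$
and
$$g'_s|_{\im(g'_s-1)}\sim\lambda g_s|_{\im(g_s-1)}\ \ (s\in\Sigma),\qquad
g'_\infty|_{\im(g'_\infty-\lambda)}\sim\lambda g_\infty|_{\im(\lambda g_\infty-1)}.$$
\end{thm}

For a local system $\cF$ with singular set $S$ and for $\alpha\ne\beta$, let $C_{\alpha,\beta}(\cF)$ be the local system on $\Gm\setminus S$ whose fibre at $t$ is
$$H^1\big(\PP^1,j_*(\cF(x)\otimes\cH_{\alpha,\beta}(t/x))\big).$$
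We have
\begin{equation}\label{kernel}
\cH_{\alpha,\beta}(t/x)\simeq\cL_\alpha(t)\otimes\cL_{\beta^{-1}}(x)\otimes\cL_{\beta/\alpha}(x-t).
\end{equation}
Hence $C_{\alpha,\beta}(\cF)\simeq\cL_\alpha\otimes\MC_{\beta/\alpha}(\cF\otimes\cL_{\beta^{-1}})$.

\begin{cor}\label{step}
Let $\cF$ be admissible with singular set $S$. Then $\cF'=C_{\alpha,\beta}(\cF)$ is admissible with the same singular set, and
\begin{enumerate}
\item $\det g'_s=(\beta/\alpha)\det g_s$ for $s\in S$;
\item $\rk\cF'=|S|+\rk(g_0-\beta)+\rk(g_\infty-\alpha)-\rk\cF$;
\item $g'_0|_{\im(g'_0-\alpha)}\sim g_0|_{\im(g_0-\beta)}$ and $g'_\infty|_{\im(g'_\infty-\beta)}\sim g_\infty|_{\im(g_\infty-\alpha)}$;
\item $(\cF')^\vee\simeq C_{\alpha^{-1},\beta^{-1}}(\cF^\vee)$.
\end{enumerate}
\end{cor}
\begin{proof}
Apply Theorem \ref{mc} with $\Sigma=S\cup\{0\}$, and note that for $s\in S$ the operator $g_s$ acts on the line $\im(g_s-1)$ by $\det g_s$. This gives everything except (4). The group $H^1(\PP^1,j_*(-))$ is the image of $H^1_c$ in $H^1$, so (4) is Poincar\'e duality.
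\end{proof}

\subsection{The convolution ring}\label{ring}
Let $K$ be the Grothendieck group of constructible sheaves of $k$-vector spaces on $\Gm$ over $\bQ$. Let $\mu:\Gm\times\Gm\to\Gm$ be the multiplication. The product
$$[A]\cdot[B]=\sum_i(-1)^i[R^i\mu_!(A\boxtimes B)]$$
makes $K$ a commutative ring, whose unit is the skyscraper sheaf at $1$. By the projection formula, $[\cL_\zeta]\cdot[A]=\chi_c(\Gm,A\otimes\cL_{\zeta^{-1}})[\cL_\zeta]$. So the classes $[\cL_\zeta]$ span an ideal $I$. Put $R=K/I$. For a local system $\cF$, let $\cl{\cF}\in R$ be the class of $-[j_*\cF]$, where $j$ is the inclusion into $\Gm$.

A class $a\in K$ has a \emph{generic part}, namely its restriction to the generic point. It also has \emph{jumps}
$$d_s(a)=(\text{virtual rank of $a$ at }s)-(\text{generic virtual rank of }a)\qquad(s\in\bQ^\times).$$
These data determine $a$, because a class with zero generic part is a combination of skyscraper sheaves. The jumps vanish on $I$, and $d_s(\cl{\cF})=\rk(g_s-1)$. Looking at generic parts, we see that an admissible $\cF$ is determined up to isomorphism by $\cl{\cF}$.

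The virtual rank of $ab$ at $t$ is the integral over $x\in\C^\times$, with respect to the Euler characteristic, of the product of the virtual ranks of $a$ at $x$ and of $b$ at $t/x$. It follows that
\begin{equation}\label{jump}
d_s(ab)=\sum_{uv=s}d_u(a)d_v(b).
\end{equation}

\begin{lem}\label{product}
Put $h_{\alpha,\beta}=\cl{\cH_{\alpha,\beta}}$ for $\alpha\ne\beta$, and $h_{\alpha,\alpha}=1$.
\begin{enumerate}
\item If $\cF$ is admissible and $\alpha\ne\beta$, then $\cl{\cF}h_{\alpha,\beta}=\cl{C_{\alpha,\beta}(\cF)}$.
\item For all $\alpha,\beta,\gamma\in k^\times$ we have $h_{\alpha,\beta}h_{\beta,\gamma}=h_{\alpha,\gamma}$.
\end{enumerate}
\end{lem}
\begin{proof}
First let $\cF$ be any local system and let $t\in\Gm\setminus S$. The sheaves $\cF(x)$ and $\cH_{\alpha,\beta}(t/x)$ have disjoint singular sets. So the tensor product of their extensions by $j_*$ to $\Gm$ is the restriction of the sheaf $M_t=j_*(\cF(x)\otimes\cH_{\alpha,\beta}(t/x))$ on $\PP^1$. The monodromy of $M_t$ at $x=t$ is a nontrivial scalar, so $H^0(\PP^1,M_t)=H^2(\PP^1,M_t)=0$. By (\ref{kernel}), as $t$ varies, the stalks of $M_t$ at $0$ and $\infty$ form direct sums of copies of $\cL_\beta$ and $\cL_\alpha$ respectively. Therefore $\cl{\cF}h_{\alpha,\beta}$ and $\cl{C_{\alpha,\beta}(\cF)}$ have the same generic part modulo the sheaves $\cL_\zeta$. By (\ref{jump}), the jumps of $\cl{\cF}h_{\alpha,\beta}$ are those of $\cl{\cF}$. Now (1) follows from Corollary \ref{step}.

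For (2) we may assume $\alpha\ne\beta\ne\gamma$. By (\ref{kernel}),
$$\cH_{\alpha,\beta}(x)\otimes\cH_{\beta,\gamma}(t/x)\simeq
\cL_\beta(t)\otimes\cL_{\alpha/\gamma}(x)\otimes\cL_{\beta/\alpha}(x-1)\otimes\cL_{\gamma/\beta}(x-t).$$
Change the coordinate on $\PP^1$ by $x=ty/(y+t-1)$, so that
$$x-1=\frac{(t-1)(y-1)}{y+t-1},\qquad x-t=\frac{-t(t-1)}{y+t-1}.$$
The sheaf becomes
$$\cL_\alpha(t)\otimes\cL_{\gamma/\alpha}(t-1)\otimes\big(\cL_{\alpha/\gamma}(y)\otimes\cL_{\beta/\alpha}(y-1)\big).$$
The factor in parentheses does not depend on $t$. It is ramified at three points of $\PP^1$ if $\gamma\ne\alpha$ and at two points if $\gamma=\alpha$. So its $H^1(\PP^1,j_*(-))$ has dimension $1$ or $0$ respectively, and $C_{\beta,\gamma}(\cH_{\alpha,\beta})$ is $\cH_{\alpha,\gamma}$ or $0$. Thus the two sides of (2) have the same generic part modulo the $\cL_\zeta$. Both have jump $1$ at $s=1$ and no other jump.
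\end{proof}

By a \emph{divisor} we mean a finitely supported function $D:k^\times\to\Z$ with $\sum_\zeta D(\zeta)=0$. By Lemma \ref{product}(2), the elements $h_{\zeta,1}$ are units of $R$, and $h_{\alpha,\beta}=h_{\alpha,1}h_{\beta,1}^{-1}$. Put
$$h_D=\prod_\zeta h_{\zeta,1}^{D(\zeta)}\in R^\times,\qquad D^\vee(\zeta)=D(\zeta^{-1}).$$

\begin{prop}\label{twist}
Let $\cF$ be admissible and let $D$ be a divisor. Up to isomorphism there is a unique admissible $\cF_D$ with $\cl{\cF_D}=\cl{\cF}h_D$. Moreover,
\begin{enumerate}
\item $\cF_D$ has the same singular set as $\cF$, and at each singular point $\det g_s$ is multiplied by $\prod_\zeta\zeta^{-D(\zeta)}$;
\item $(\cF_D)^\vee\simeq(\cF^\vee)_{D^\vee}$;
\item if $\cG$ is admissible and $\cF_D\simeq\cG_D$, then $\cF\simeq\cG$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $D=\sum_i([\alpha_i]-[\beta_i])$ with $\alpha_i\ne\beta_i$ and apply the operations $C_{\alpha_i,\beta_i}$ one after another. By Lemma \ref{product} the result has class $\cl{\cF}h_D$, and this class determines it. Corollary \ref{step} gives (1) and (2). Assertion (3) holds because $h_D$ is a unit.
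\end{proof}

\section{Local mod 2 computations}\label{local}
Let $\cF$ be admissible and put $N=|S|$. For $\zeta\in k^\times$, let $b_0(\zeta)$ and $b_\infty(\zeta)$ be the numbers of Jordan blocks with eigenvalue $\zeta$ of $g_0$ and $g_\infty$. The Euler--Poincar\'e formula gives
$$N-b_0(\zeta)-b_\infty(\zeta)=\dim H^1\big(\PP^1,j_*(\cF\otimes\cL_{\zeta^{-1}})\big)\ge0.$$
So the following definition makes sense.

\begin{dfn}
The exponents of $\cF$ at $\zeta$ form the multiset $e_\cF(\zeta)$ of $N$ integers which consists of the sizes of the Jordan blocks of $g_0$ with eigenvalue $\zeta$, the negatives of the sizes of the Jordan blocks of $g_\infty$ with eigenvalue $\zeta$, and $N-b_0(\zeta)-b_\infty(\zeta)$ zeros.
\end{dfn}

The positive exponents add up to $\rk\cF$ and the negative ones to $-\rk\cF$. Hence
\begin{equation}\label{rank}
\rk\cF=\frac12\sum_{\zeta\in k^\times}\ \sum_{e\in e_\cF(\zeta)}|e|.
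\end{equation}

\begin{prop}\label{shift}
For every divisor $D$ and every $\zeta\in k^\times$, the multiset $e_{\cF_D}(\zeta)$ is obtained by adding $D(\zeta)$ to each member of $e_\cF(\zeta)$.
\end{prop}
\begin{proof}
It suffices to treat $D=[\alpha]-[\beta]$, for which $\cF_D=\cF'=C_{\alpha,\beta}(\cF)$. By Corollary \ref{step}(3), the Jordan blocks with eigenvalues other than $\alpha,\beta$ do not change.

Consider the eigenvalue $\alpha$. By the same statement, the blocks of $g'_\infty$ are those of $g_\infty$ shortened by one. The blocks of $g'_0$ are those of $g_0$ lengthened by one, together with some new blocks of size one. By Corollary \ref{step}(2) and (3), the total number of blocks of $g'_0$ with eigenvalue $\alpha$ is
$$\rk\cF'-\rk(g'_0-\alpha)=\rk\cF'-\rk(g_0-\beta)=N-b_\infty(\alpha).$$
So there are $N-b_0(\alpha)-b_\infty(\alpha)$ new blocks, one for each zero in $e_\cF(\alpha)$. Thus every exponent at $\alpha$ increases by one.

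For the eigenvalue $\beta$ the roles of $0$ and $\infty$ are interchanged. The blocks at $0$ are shortened, those at $\infty$ are lengthened, and $g'_\infty$ has $N-b_0(\beta)$ blocks with eigenvalue $\beta$. So every exponent at $\beta$ decreases by one.
\end{proof}

\section{Some coverings with group $\GL_3(\F_2)$}\label{seeds}
A regular Galois extension of $\Q(t)$ with group $\GL_3(\F_2)$ defines, through the natural representation, an irreducible local system of rank three. Its isomorphism class is fixed by $G_\Q$ and by the Frobenius automorphism of $k$. It is not self-dual, since an element of order $7$ is not conjugate to its inverse in $\GL_3(k)$.

In $\GL_3(\F_2)$ an involution is a transvection, with Jordan blocks of sizes $2$ and $1$. An element of order $3$ has the three cube roots of unity as eigenvalues. An element of order $4$ is a single unipotent block. Let $\mu_3\subset k^\times$ be the group of cube roots of unity, and let $\iota(t)=-t$.

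\begin{prop}\label{three}
There are three regular Galois extensions of $\Q(t)$ with group $\GL_3(\F_2)$ whose local systems $\cK_0,\cK_1,\cK_2$ are admissible and have the following invariants. All exponents not listed are zero.
$$
\begin{array}{c|c|c|c|l}
 & N & \text{order of }g_0 & \text{order of }g_\infty & \text{exponents}\\ \hline
\cK_0 & 2 & 3 & 3 & e(\zeta)=\{1,-1\}\text{ for }\zeta\in\mu_3\\
\cK_1 & 2 & 4 & 4 & e(1)=\{3,-3\}\\
\cK_2 & 3 & 2 & 4 & e(1)=\{2,1,-3\}
\end{array}
$$
Moreover $\iota^*\cK_0\simeq\cK_0^\vee$.
\end{prop}

The last column follows from the others. So in each case we need a covering with the stated orders at $0$ and $\infty$, and with $N$ further branch points of order two.

\subsection{A rigid triple in $\PGL_2(\F_7)$}
Let $\Gamma=\PGL_2(\F_7)\simeq\Aut(\GL_3(\F_2))$, a group of order $336$. Let $C_2$ be the class of the $21$ involutions of $\PSL_2(\F_7)$. They have no fixed point on $\PP^1(\F_7)$. Let $C_6$ be the class of the $56$ elements of order $6$. They generate the split tori and lie outside $\PSL_2(\F_7)$. Both classes are rational.

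The irreducible characters of degree $8$ vanish on $C_2$, and those of degree $6$ vanish on $C_6$. The two characters of degree $1$ take the values $1$ on $C_2$ and $\pm1$ on $C_6$. The two of degree $7$ take the values $-1$ on $C_2$ and $\pm1$ on $C_6$. By Frobenius' formula, the number of triples in $C_6\times C_2\times C_6$ with product one is
$$\frac{56\cdot21\cdot56}{336}\Big(2-\frac27\Big)=336.$$
A maximal subgroup of $\Gamma$ which meets $C_6$ is a Borel subgroup or a dihedral group of order $12$ (see \cite{Atlas}). A Borel subgroup does not meet $C_2$. In the dihedral group, a product of two elements of order $6$ has order $1$ or $3$. Hence each of the $336$ triples generates $\Gamma$, and they form a single orbit under conjugation.

By the rigidity theorem \cite[Theorem 8.1.1]{Se}, there is a regular Galois extension $E/\Q(u)$ with group $\Gamma$, branched exactly at $u=0,1,\infty$ with classes $C_6,C_2,C_6$. The fixed field of $\PSL_2(\F_7)$ is a quadratic extension branched at $0$ and $\infty$. So it is $\Q(t)$ with $t^2=cu$ for some $c\in\Q^\times$. The extension $E/\Q(t)$ has group $\GL_3(\F_2)$. Its inertia groups have order $3$ at $0,\infty$ and order $2$ at $\pm\sqrt c$. Let $\cK_0$ be its local system. A lift of $\iota$ to $E$ induces an outer automorphism of $\GL_3(\F_2)$, and this carries the natural representation to its dual. Hence $\iota^*\cK_0\simeq\cK_0^\vee$.

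\subsection{Two rational functions of degree seven}\label{seven}
Families of rational functions of degree $7$ with group $\GL_3(\F_2)$ are well known (\cite{La}, \cite{Ma}). We need two with particular rational branch points. Following the classical method (see \cite{Fr}), we determine their groups by factoring a polynomial with separated variables. Put
\begin{align*}
A_1(x)&=(x-2)^4(3x+5)^2(x+9),\\
B_1(y)&=4(2y-3)^4(4y+5)^2(y+4),\\
A_2(x)&=(2x-1)^2(x+1)^2(3x-1)(12x^2-4x-9),\\
B_2(y)&=(4y^2+8y-3)^2(2y-1)(2y-3)(y+3),
\end{align*}
and
$$f_i(x)=\frac{A_i(x)}{x^2(x-1)}\qquad(i=1,2).$$

\begin{lem}\label{deg7}
For $i=1,2$, the polynomial $A_i(x)-tx^2(x-1)$ has Galois group $\GL_3(\F_2)$ over both $\Q(t)$ and $\bQ(t)$.
\end{lem}
\begin{proof}
Expanding both sides, one verifies the identity
\begin{equation}\label{factor}
9y^2(y-1)A_i(x)+x^2(x-1)B_i(y)=H_i(x,y)J_i(x,y),
\end{equation}
where
\begin{align*}
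H_1&=-9yx^3+3y(8y-5)x^2-4(y-1)(8y^2+6y-45)x-180(y-1),\\
J_1&=-180y^2-(y-1)\big[9yx^4+24y(y+1)x^3\\
&\hspace{32mm}+(32y^3+32y^2-213y-180)x^2-8y^2(4y+7)x\big],\\
H_2&=36yx^3-12y(2y+1)x^2+(y-1)(8y^2+24y+9)x-9(y-1),\\
J_2&=-9y^2+(y-1)\big[36yx^4+24y(y+1)x^3\\
&\hspace{32mm}+(8y^3+8y^2-51y+9)x^2-8y^2(y+4)x\big].
\end{align*}
Both Galois groups are transitive of degree $7$. They contain an element of order $4$, since the poles of $f_i$ have orders $4,2,1$. By the list of transitive groups of degree $7$, each of them is $\GL_3(\F_2)$, $A_7$ or $S_7$.

Consider the extension $\Q(y)/\Q(t)$ of degree $7$ given by $t=-B_i(y)/(9y^2(y-1))$. By (\ref{factor}), our polynomial has a cubic factor over $\Q(y)$. So its Galois group over $\Q(t)$ has an orbit of length at most $7$ on the $35$ sets of three roots. This excludes $A_7$ and $S_7$ for both groups.
\end{proof}

Let $\cK_i$ be the local system of the splitting field. The orders of the zeros and poles of $f_i$ show that $g_0$ and $g_\infty$ have the orders stated in Proposition \ref{three}. The remaining critical points of $f_i$ are the zeros of $f_i'/f_i$ in $\C$. For $i=1$ and $i=2$ they are the roots of
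$$6x^4+38x^3+x^2+85x-90$$
and
$$144x^6-216x^5-16x^4+108x^3-34x^2+25x-9$$
respectively. The first polynomial is separable modulo $7$, and the second is separable modulo $5$. Hence all these critical points are simple, and all other inertia groups have order $2$. An involution of $\GL_3(\F_2)$ acts on seven points as a product of two transpositions. So $N=4/2=2$ for $\cK_1$ and $N=6/2=3$ for $\cK_2$. This completes the proof of Proposition \ref{three}.

\section{Global monodromy}\label{global}

\subsection{Descent}
We call a divisor $D$ \emph{rational} if $D(\zeta)$ depends only on the order of $\zeta$. For odd $m$, let $\Phi_m\in\F_2[z]$ be the $m$-th cyclotomic polynomial. The rational divisors are the divisors of the functions $\phi=\prod_{m\ {\rm odd}}\Phi_m^{a_m}$ whose numerator and denominator have the same degree. A rational divisor satisfies $D^\vee=D$. Since $k^\times$ has no element of order two, it follows that
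\begin{equation}\label{even}
D(1)\equiv0\pmod2,\qquad\prod_\zeta\zeta^{D(\zeta)}=1.
\end{equation}

\begin{prop}\label{descent}
Let $\cK$ be one of $\cK_0,\cK_1,\cK_2$, with singular set $S$, and regard $U=\Gm\setminus S$ as a curve over $\Q$. Let $D$ be a rational divisor and put $n=\rk\cK_D$. Then there is a continuous homomorphism
$$\rho:\pi_1(U)\lra\GL_n(\F_2)$$
whose restriction $\rho_0$ to $\pi_1(U_{\bQ})$ becomes the monodromy representation of $\cK_D$ over $k$. It is the only extension of $\rho_0$ with values in $\GL_n(\F_2)$. The representation $\rho_0$ is absolutely irreducible and not self-dual, and $g_s$ is a transvection for each $s\in S$.
\end{prop}
\begin{proof}
The group $G_\Q$ acts on $K$ by pull-back. It acts by ring automorphisms, because $\mu$ is defined over $\Q$. The Frobenius automorphism of $k$ also acts on the ring $K$. Each of these automorphisms sends $\cL_\zeta$ to $\cL_{\zeta^a}$ and $\cH_{\zeta,1}$ to $\cH_{\zeta^a,1}$, where $\zeta\mapsto\zeta^a$ is an automorphism of the group $k^\times$. Hence they act on $R$ and fix $h_D$. They also fix $\cl{\cK}$, and therefore $\cl{\cK_D}$. So the isomorphism class of $\cK_D$ is fixed by Frobenius and by $G_\Q$.

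An irreducible representation of a finite group over $k$ which is isomorphic to its Frobenius conjugate is realizable over $\F_2$. This gives $\rho_0$. For $\sigma\in\pi_1(U)$, the representations $\gamma\mapsto\rho_0(\sigma\gamma\sigma^{-1})$ and $\rho_0$ are isomorphic over $k$, and hence over $\F_2$. So there is $\rho(\sigma)\in\GL_n(\F_2)$ such that
$$\rho_0(\sigma\gamma\sigma^{-1})=\rho(\sigma)\rho_0(\gamma)\rho(\sigma)^{-1}\qquad(\gamma\in\pi_1(U_{\bQ})).$$
By Schur's lemma and $\F_2^\times=1$, this element is unique. Hence $\rho$ is a homomorphism, and it is the only one extending $\rho_0$. It is continuous because $\pi_1(U_{\bQ})$ is topologically finitely generated.

Since $\cK_D$ is admissible, $\rk(g_s-1)=1$ for $s\in S$. Finally $(\cK_D)^\vee\simeq(\cK^\vee)_D$ by Proposition \ref{twist}(2). As $\cK^\vee\not\simeq\cK$, Proposition \ref{twist}(3) shows that $\cK_D$ is not self-dual.
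\end{proof}

\subsection{Fullness}

\begin{prop}\label{full}
Keep the notation of Proposition \ref{descent}. Assume that
\begin{equation}\label{star}
\text{there is no $\xi\ne1$ in $k^\times$ such that $e_{\cK_D}(\xi\zeta)=e_{\cK_D}(\zeta)$ for all $\zeta\in k^\times$.}
\end{equation}
Then $\rho_0$ is surjective. Hence $\rho$ cuts out a regular Galois extension of $\Q(t)$ with group $\GL_n(\F_2)$, unramified outside $S\cup\{0,\infty\}$.
\end{prop}
\begin{proof}
Let $G$ be the image of $\rho_0$ and let $G_0$ be the subgroup generated by the conjugates of the transvections $g_s$, $s\in S$. Then $G/G_0$ is a quotient of $\pi_1(\C^\times)$. It is generated by the image of $g_0$, which is also the image of $g_\infty$.

Suppose that $G\ne\GL_n(\F_2)$, and let $r$ be the prime given by Lemma \ref{crit}. If $r$ is odd and $\xi$ has order $r$, then $g_0\sim\xi g_0$ and $g_\infty\sim\xi g_\infty$. This contradicts (\ref{star}). If $r=2$, all members of $e_{\cK_D}(1)$ are even. But $e_\cK(1)$ has an odd member by Proposition \ref{three}, and $D(1)$ is even by (\ref{even}). This contradicts Proposition \ref{shift}.

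So $\rho_0$ is surjective. The extension is regular because $\rho$ and $\rho_0$ have the same image.
\end{proof}

\subsection{All ranks}

\begin{thm}\label{all}
For every $n\ge4$ there are $\cK\in\{\cK_0,\cK_1,\cK_2\}$ and a rational divisor $D$ such that $\cK_D$ has rank $n$ and satisfies $(\ref{star})$. One can take $\cK=\cK_1$ for $n=5,11$, $\cK=\cK_2$ for $n=6,7$, and $\cK=\cK_0$ for all other $n$. Consequently Theorem \ref{main} holds.
\end{thm}
\begin{proof}
We begin with $\cK=\cK_0$. By Proposition \ref{shift}, the exponents of $\cK_D$ at $\zeta$ are $\{D(\zeta)+1,D(\zeta)-1\}$ if $\zeta\in\mu_3$, and $\{D(\zeta),D(\zeta)\}$ otherwise. By (\ref{rank}),
\begin{equation}\label{rank0}
\rk\cK_D=\sum_\zeta|D(\zeta)|+\sharp\{\zeta\in\mu_3\mid D(\zeta)=0\}.
\end{equation}
The polynomials $\Phi_5,\Phi_7$ have degrees $4,6$. So for $m\ge2$ there is a product $P_m$ of powers of them of degree $2m$. The polynomials $\Phi_9,\Phi_{15},\Phi_{11}$ have degrees $6,8,10$. So for $m\ge3$ there is a product $Q_m$ of powers of them of degree $2m$. Let $D$ be the divisor of the function $\phi$ in the following table. The last column is given by (\ref{rank0}).
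$$
\begin{array}{c|c|l}
\phi & \text{range} & \rk\cK_D\\ \hline
\Phi_3^m/\Phi_1^{2m} & m\ge1 & 4m\\
P_m/\Phi_3^m & m\ge2 & 4m+1\\
P_m/\Phi_1^{2m} & m\ge2 & 4m+2\\
P_m/Q_m & m\ge3 & 4m+3
\end{array}
$$
This covers all $n\ge4$ except $5,6,7,11$.

Suppose that the exponents are invariant under multiplication by some $\xi\ne1$. The two exponents at $\zeta$ are distinct exactly when $\zeta\in\mu_3$, so $\xi$ has order $3$. Their mean is $D(\zeta)$, so $D(\xi\zeta)=D(\zeta)$ for all $\zeta$. In the first three rows this fails for $\zeta=1$. In the last row take $\zeta$ of order $5$ or $7$ with $D(\zeta)>0$. Then $\xi\zeta$ has order $15$ or $21$, and $D(\xi\zeta)\le0$. Hence (\ref{star}) holds in every row.

The four remaining ranks are given by the next table, in which $\omega$ is an element of order $3$ and $\eta$ an element of order $5$. The exponents come from Proposition \ref{shift}, and those at all other points vanish.
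$$
\begin{array}{c|c|c|c|c|c}
\cK & \phi & e(1) & e(\omega) & e(\eta) & \rk\cK_D\\ \hline
\cK_1 & \Phi_1^2/\Phi_3 & \{5,-1\} & \{-1,-1\} & \{0,0\} & 5\\
\cK_2 & \Phi_3/\Phi_1^2 & \{0,-1,-5\} & \{1,1,1\} & \{0,0,0\} & 6\\
\cK_2 & \Phi_1^2/\Phi_3 & \{4,3,-1\} & \{-1,-1,-1\} & \{0,0,0\} & 7\\
\cK_1 & \Phi_5/\Phi_3^2 & \{3,-3\} & \{-2,-2\} & \{1,1\} & 11
\end{array}
$$
Here $\zeta=1$ is the only point at which the exponents are not all equal, so (\ref{star}) holds.

Proposition \ref{full} now proves Theorem \ref{main} for $n\ge4$, with at most $N+2$ branch points. For $n=3$ we use $\cK_0$ itself, and for $n=2$ the splitting field of $x^3-3x-t$. The case $n=1$ is trivial.
\end{proof}

\section{A variant}\label{variant}
Let $G$ be a finite non-abelian simple group. Following Matzat \cite{Mat}, a regular Galois extension $E/\Q(t)$ with group $G$ is called a \emph{GAR-realization} if the following conditions hold.
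\begin{itemize}
\item[(A)] There is a group $A$ of automorphisms of $E$ which contains $G$ as a normal subgroup and maps isomorphically onto $\Aut(G)$ by conjugation.
\item[(R)] Every field $L$ with $E^A\subset L\subset\bQ(t)$ and $L\bQ=\bQ(t)$ is a rational function field over $L\cap\bQ$.
\end{itemize}
Matzat proved that a finite embedding problem over a number field has a proper solution if every composition factor of its kernel has a GAR-realization (\cite{Mat}, see also \cite[Chapter IV, Section 3]{MM}).

\begin{thm}\label{gar}
Let $n\ge3$ and $n\ne5,6,7,11$. Then $\GL_n(\F_2)$ has a GAR-realization $E/\Q(t)$ with $E^A=\Q(t^2)$.
\end{thm}
\begin{proof}
Put $\cF=(\cK_0)_D$, with $D$ as in Theorem \ref{all} if $n\ge4$ and $D=0$ if $n=3$. Let $\rho$ be given by Proposition \ref{descent}, and let $E/\Q(t)$ be the regular extension with group $G=\GL_n(\F_2)$ which it cuts out.

On the ring $R$, the map $\iota^*$ is multiplication by the skyscraper sheaf at $-1$, so it commutes with multiplication by $h_D$. By Propositions \ref{three} and \ref{twist},
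$$\iota^*\cF\simeq(\iota^*\cK_0)_D\simeq(\cK_0^\vee)_D\simeq\cF^\vee.$$
By the uniqueness in Proposition \ref{descent}, this implies $\iota^*\rho\simeq\rho^\vee$. In particular $\iota^*\rho$ and $\rho$ have the same kernel, so $E/\Q(t^2)$ is Galois. Its group $A$ contains $G$ with index two, and an element of $A\setminus G$ carries the natural representation of $G$ to its dual. Since $G$ has trivial centre and its outer automorphism group has order two, the map $A\to\Aut(G)$ is an isomorphism. This proves (A).

Let $L$ be as in (R) and put $F=L\cap\bQ$. Then $L$ is a quadratic extension of $F(t^2)$ which becomes $\bQ(t)$ over $\bQ$. By Kummer theory $L=F(\sqrt{a}\,t)$ for some $a\in F^\times$. This proves (R).
\end{proof}

Together with Matzat's theorem this gives Theorem \ref{main-aut}.

\begin{cor}\label{embed}
Let $F'/F$ be a finite Galois extension of number fields and let $\widetilde G\to\Gal(F'/F)$ be a surjection of finite groups. Suppose that each composition factor of the kernel is isomorphic to $\GL_n(\F_2)$ for some $n\ge3$ with $n\ne5,6,7,11$. Then there is a Galois extension of $F$ which contains $F'$, has group $\widetilde G$, and induces the given surjection.
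\end{cor}

\begin{rmk}
The local systems $\cK_1$ and $\cK_2$ were not constructed with a symmetry like $\iota$. For $n=5,6,7,11$ our argument therefore realizes $\GL_n(\F_2)$ but gives no information on its automorphism group.
\end{rmk}

\end{document}
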